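\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Non-linear projections of self-similar sets]{Dimension, length and interior of non-linear projections of self-similar sets in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\'ar\'any proved that certain non-linear functions map every homothetic self-similar set in $\R^3$ of dimension greater than $1$, not contained in a plane, onto a set of dimension $1$. We consider a self-similar set $\Lambda\subset\R^d$ lying in no hyperplane and an analytic function $g$ with linearly independent partial derivatives, and show that $\dim_Hg(\Lambda)=\min\{1,\dim_H\Lambda\}$. When the rotation group is virtually abelian, as it is for homothetic and for planar sets, we show that $g(\Lambda)$ has positive Lebesgue measure if $\dim_H\Lambda>1$, and contains an interval if $\dim_H\Lambda>2$ and the level sets of $g$ are not all flat. If such a set has dimension greater than $1$, then all its pinned distance sets have positive measure and its distance set contains an interval. We also prove a conjecture of Banaji and Yu: an algebraic product of self-similar subsets of the line has positive measure if their dimensions sum to more than $1$.
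\end{abstract}

\maketitle

\section{Introduction and Statements}

Consider an iterated function system (IFS) of similarities of $\R^d$,
\begin{equation}\label{eIFS}
\Phi=\{f_i(x)=\lambda_iO_ix+t_i\}_{i=1}^q,\qquad \lambda_i\in(0,1),\quad O_i\in O(d),\quad t_i\in\R^d.
\end{equation}
Its attractor, the non-empty compact set $\Lambda=\bigcup_if_i(\Lambda)$, is a \emph{self-similar set}. The strong separation condition (SSC) asks that this union be disjoint; none of our main results assumes any separation. The set $\Lambda$ is \emph{homothetic} if every $O_i$ is the identity. We call it \emph{virtually abelian} if the group generated by the $O_i$ has an abelian subgroup of finite index. This covers all homothetic sets and all self-similar sets in the line or the plane. By a \emph{product set} we mean $\Lambda_1\times\dots\times\Lambda_d$, where the $\Lambda_j\subset\R$ are self-similar, with no relation between their contraction ratios.

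For a Borel set $A\subset\R^d$, almost every projection to a line has Hausdorff dimension $\min\{1,\dim_HA\}$, has positive Lebesgue measure if $\dim_HA>1$, and contains an interval if $\dim_HA>2$; see \cite{M}. For a self-similar set one hopes to obtain these conclusions for a prescribed map. In the presence of dense rotations, the dimension formula holds for every non-singular $C^1$ map, by Hochman and Shmerkin \cite{HS} and Farkas \cite{Fa}. Without rotations a linear map can lower the dimension, and non-linearity has to take their place. In the plane this was carried out by Hochman, see \cite[Proposition~2.6]{BLZ}.

B\'ar\'any \cite[Theorem~1.1]{B} treated homothetic sets $\Lambda\subset\R^3$ with $\dim_H\Lambda>1$ which lie in no plane. Write $n_g=\nabla g/|\nabla g|$. He proved that $\dim_Hg(\Lambda)=1$ for every $C^1$ function $g$, non-singular on $\Lambda$, for which $n_g(x)$ depends only on $x/|x|$, the dependence being bi-Lipschitz for $x\in\Lambda$. The dimension of linear projections has since become much better understood, through the work of Algom and Shmerkin \cite{AS} and Wu \cite{W} and the recent proofs of the exact overlaps conjecture on the line \cite{OA1,KK}.

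Less is known about Lebesgue measure. For linear projections there are the results of Shmerkin and Solomyak \cite{SS}, valid outside a small set of directions, and those of Jin and Sahlsten \cite{JS,JS2}, valid in all directions for dense rotations in $d\geq3$ or under Diophantine conditions. Algom, Rodriguez Hertz and Wang \cite{ARW} treat sums and projections of self-conformal sets, assuming that the dynamics is not conjugate to a linear one; this assumption excludes smooth images of self-similar sets. For non-linear images of self-similar sets, Yu \cite{Y} and Banaji and Yu \cite{BY} obtained positive measure and interior when the sets are sufficiently large, at thresholds above the expected ones.

Our main result gives all three conclusions of the projection theorem, at the same thresholds, for a prescribed non-linear function.

\begin{theorem}\label{tmain}
Let $\Lambda\subset\R^d$, $d\geq2$, be a self-similar set or a product set which is not contained in a hyperplane. Let $g$ be real analytic on a connected open set $V\supset\Lambda$, and suppose that the functions $\partial_1g,\dots,\partial_dg$ are linearly independent over $\R$. Then
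\begin{enumerate}
\item $\dim_Hg(\Lambda)=\min\{1,\dim_H\Lambda\}$.
\end{enumerate}
If $\Lambda$ is virtually abelian or a product set, then in addition
\begin{enumerate}\setcounter{enumi}{1}
\item $g(\Lambda)$ has positive Lebesgue measure if $\dim_H\Lambda>1$;
\item $g(\Lambda)$ contains an interval if $\dim_H\Lambda>2$ and $g$ is curved at some point of $V$.
\end{enumerate}
\end{theorem}

Here intervals are non-degenerate, and $g$ is \emph{curved at $x$} if $\nabla g(x)\neq0$ and the quadratic form $\Hess g(x)$ does not vanish identically on $\nabla g(x)^\perp$. The independence of the partial derivatives cannot be omitted, and (2) can fail when $\dim_H\Lambda=1$; see Remark~\ref{rsharp}. Part (1) is deduced from theorems of Hochman \cite{H} and of Algom and Shmerkin \cite{AS}. The main contribution is in parts (2) and (3). In $\R^3$ the assumption on the rotations can be removed from (2) with the help of \cite{JS}; see Corollary~\ref{cR3}.

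Analyticity serves only to find one point of $\Lambda$ at which the next theorem applies.

\begin{theorem}\label{tpoint}
Let $\Lambda$ be as in Theorem~\ref{tmain}. There is a cone $E\subset\R^d$, with $0\in E$ and $\dim_H(E\cap S^{d-1})\leq d-2$, which has the following property. Let $g$ be $C^1$ near $\Lambda$, and suppose that $\nabla g(x)\notin E$ for some $x\in\Lambda$. Then
\begin{enumerate}
\item $\dim_Hg(\Lambda)=\min\{1,\dim_H\Lambda\}$.
\end{enumerate}
If $g$ is $C^2$ and $\Lambda$ is virtually abelian or a product set, then in addition
\begin{enumerate}\setcounter{enumi}{1}
\item $g(\Lambda)$ has positive Lebesgue measure if $\dim_H\Lambda>1$ and the derivative $Dn_g(x)$ is non-zero;
\item $g(\Lambda)$ contains an interval if $\dim_H\Lambda>2$ and $g$ is curved at $x$.
\end{enumerate}
\end{theorem}

The hypotheses of B\'ar\'any's theorem imply those of part (1), and for $C^2$ functions they imply those of part (2); see Corollary~\ref{cB}.

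We give two applications. The first concerns the distance set $D(A)=\{|x-y|:x,y\in A\}$ and the pinned distance sets $D_a(A)=\{|x-a|:x\in A\}$. Falconer's conjecture, that $D(A)$ has positive measure when $\dim_HA>d/2$, was recently proved in \cite{OA2}; see also \cite{ILL}. Mattila and Sj\"olin \cite{MS} showed that $D(A)$ contains an interval when $\dim_HA>(d+1)/2$. For the dimension of $D_a(A)$ at typical pins see \cite{CSWZ}, and for self-similar sets see \cite{O,B}. In our setting the threshold is $1$ in every ambient dimension, and no pin is exceptional.

\begin{theorem}\label{tdist}
Let $\Lambda\subset\R^d$ be self-similar. Then $\dim_HD_a(\Lambda)=\min\{1,\dim_H\Lambda\}$ for every $a\in\R^d$. Suppose also that $\Lambda$ is virtually abelian. If $\dim_H\Lambda>1$, then every $D_a(\Lambda)$ has positive Lebesgue measure and $D(\Lambda)$ contains an interval. If $\dim_H\Lambda>2$, then every $D_a(\Lambda)$ contains an interval.
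\end{theorem}

The second application concerns the algebraic product $\Lambda_1\cdots\Lambda_d=\{x_1\cdots x_d:x_j\in\Lambda_j\}$ of self-similar subsets of the line. By \cite[Theorem~1.3]{B}, $\dim_H(\Lambda\cdot\Lambda\cdot\Lambda)=1$ if $\dim_H\Lambda>1/3$. Banaji and Yu \cite{BY} proved that a product of two such sets has positive measure if both dimensions exceed $0.765\ldots$, and that a product of three contains an interval if all dimensions exceed $0.850\ldots$. We lower these numbers to $1/2$ and $2/3$. The first assertion below is \cite[Conjecture~4.5]{BY}.

\begin{theorem}\label{tprod}
Let $\Lambda_1,\dots,\Lambda_d\subset\R$, $d\geq2$, be self-similar sets, none of them a singleton. Then $\Lambda_1\cdots\Lambda_d$ has positive Lebesgue measure if $\sum_j\dim_H\Lambda_j>1$, and contains an interval if $\sum_j\dim_H\Lambda_j>2$.
\end{theorem}

To prove (2) and (3) we place on $\Lambda$ a convolution in which one factor supplies Fourier decay and the others have projections of full dimension. For linear projections this splitting is due to Shmerkin \cite{S1}; see also \cite{SS}. We use Shmerkin's theorem on $L^q$ dimensions \cite{S2} in the single direction $\nabla g(x)$. On a small enough cylinder near $x$, its conclusion survives for all directions that occur, with an arbitrarily small loss in the exponent. The Fourier decay is available at most points of the cylinder, because the gradient turns. Its exponent does not deteriorate as the cylinder shrinks, so it outweighs the loss. The use of a turning gradient to avoid bad frequencies goes back to Kaufman \cite{K}, see also \cite{MoS,BY}, and $L^1$ norms of frequency pieces are renormalised over cylinders in \cite{JS,ARW}. To obtain an interval we prove, in addition, that the points without Fourier decay are rare along \emph{every} level set of $g$.

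\section{Preliminaries and linear projections}

For a word $w=i_1\dots i_n$ we write $f_w=f_{i_1}\circ\dots\circ f_{i_n}$, and $\lambda_wO_w$ is the linear part of $f_w$. Put $\pi_v(x)=\ip vx$ and $\widehat\mu(\xi)=\int e^{-2\pi i\ip\xi x}d\mu(x)$. Balls $B(x,r)$ are closed, and $\lesssim$ means inequality up to a constant factor.

We use two standard estimates. For a probability measure $\nu$ on $\R^m$,
\begin{equation}\label{eF1}
\nu(B(y,r))\lesssim r^m\int_{|\xi|\leq1/r}|\widehat\nu(\xi)|\,d\xi.
\end{equation}
For a complex measure $\nu$ on $\R$ with $|\nu|(\R)\leq1$,
\begin{equation}\label{eF2}
\int_{|\xi|\leq T}|\widehat\nu(\xi)|^2d\xi\lesssim T\sup_t|\nu|(B(t,1/T)).
\end{equation}
For the first, majorise the ball by a bump function with Fourier support in $B(0,1/r)$. For the second, smooth $\nu$ at scale $1/T$ and use Plancherel's theorem with $\|f\|_2^2\leq\|f\|_1\|f\|_\infty$.

A \emph{digit measure} with ratio $\lambda\in(0,1)$ is the law $\mu$ of a series $\sum_{j\geq0}\lambda^jX_j$, where the \emph{digits} $X_j\in\R^d$ are independent and uniformly bounded, and take a uniformly bounded number of values. The digits are regarded as part of the data. Let $\mu_n$ be the law of $\sum_{j<n}\lambda^jX_j$, and let the \emph{tail} $\mu^{(n)}$ be the law of $\sum_{j\geq0}\lambda^jX_{n+j}$. Thus $\mu$ is the law of $y+\lambda^nz$, with $y\sim\mu_n$ and $z\sim\mu^{(n)}$ independent. A ball $B=B(0,R)$ is \emph{large} for $\mu$ if $R\geq1$ and $|X_j|\leq(1-\lambda)R$ for all $j$. In that case $B$ supports every tail, and $y+\lambda^nB\subset B$ for $y\in\spt\mu_n$.

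We say that $\mu$ is \emph{spanning} if there is $c>0$ such that each $X_j$ has values $a_{j,0},\dots,a_{j,d}$, each of probability at least $c$, with $|\det(a_{j,i}-a_{j,0})_{i=1}^d|\geq c$. We say that $\mu$ has \emph{exponent $a$ along} a linear map $L:\R^d\to\R^m$ if there is $C$ such that
\[
L_*\mu^{(n)}(B(t,r))\leq Cr^a\qquad\text{for all }n\geq0,\ t\in\R^m,\ r>0.
\]
A convolution of digit measures with the same ratio is a digit measure, and it inherits either property from any one factor.

The first lemma is a version, for Frostman exponents, of the semicontinuity principle of \cite{PS,HS}.

\begin{lemma}\label{lstable}
Suppose that $\mu$ has exponent $a$ along $L$, let $0<a'<a$, and let $B$ be large for $\mu$. There are $\eta,C'>0$ such that
\[
h_*\mu^{(n)}(B(t,r))\leq C'r^{a'}\qquad\text{for all }n,t,r,
\]
whenever $h:B\to\R^m$ is $C^1$ and $\|Dh-L\|\leq\eta$ on $B$.
\end{lemma}

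\begin{proof}
Put $A=4R(\|L\|+1)$. Choose $\ell$ with $\lambda^\ell\leq1/2$ and $C(2A\lambda^\ell)^a\leq\lambda^{a'\ell}$, and then $\eta\leq1$ with $\eta R\leq A\lambda^\ell$. These choices serve for all tails, so we may take $n=0$. Let $p_j=\mu\{|h-t|\leq A\lambda^j\}$. For $y\in\spt\mu_j$ and $z\in B$,
\[
|h(y+\lambda^jz)-h(y)-\lambda^jLz|\leq A\lambda^{j+\ell}.
\]
Given $y$, the event $|h(y+\lambda^jz)-t|\leq A\lambda^{j+\ell}$ therefore confines $Lz$ to a ball of radius $2A\lambda^\ell$, and has $\mu^{(j)}$-probability at most $\lambda^{a'\ell}$. If it occurs for one $z\in B$, then for every $z\in B$
\[
|h(y+\lambda^jz)-t|\leq A\lambda^j/2+2R(\|L\|+1)\lambda^j=A\lambda^j.
\]
The set of such $y$ has $\mu_j$-measure at most $p_j$. Hence $p_{j+\ell}\leq\lambda^{a'\ell}p_j$, and we conclude by iteration.
\end{proof}

Next comes the Erd\H os--Kahane counting argument, in a form close to that of \cite{K,MoS}.

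\begin{lemma}\label{lEK}
Let $\mu$ be spanning and $\tau>0$. There are $\sigma=\sigma(\tau)\in(0,\tau]$ and $C$ such that, for all $n\geq0$ and $T\geq1$, the set
\[
\{\xi\in B(0,T):|\widehat{\mu^{(n)}}(\xi)|>T^{-\sigma}\}
\]
can be covered by $CT^\tau$ balls of radius $1$.
\end{lemma}

\begin{proof}
All constants will depend only on $\tau,d,\lambda,c$ and the bound on the digits, so we take $n=0$. We have $\widehat\mu(\xi)=\prod_j\chi_j(\lambda^j\xi)$, where $\chi_j$ is the Fourier transform of the law of $X_j$. The lattices
\[
\Gamma_j=\{\zeta:\ip\zeta{a_{j,i}-a_{j,0}}\in\Z\text{ for }1\leq i\leq d\}
\]
have uniformly bounded covering radii, and distinct points of $\Gamma_j$ are more than $2b(1+\lambda^{-1})$ apart, for some $b>0$ independent of $j$. If $\dist(\zeta,\Gamma_j)>b$, then one of the numbers $\ip\zeta{a_{j,i}-a_{j,0}}$ is bounded away from $\Z$. In that case $|\chi_j(\zeta)|\leq\theta$, for a fixed $\theta\in(0,1)$.

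Let $m\geq0$ be least with $\lambda^mT\leq1$, and let $\xi$ belong to the set in question. For $0\leq j\leq m$, let $k_j\in\Gamma_j$ be a point nearest to $\lambda^j\xi$, and call $j$ \emph{far} if $|k_j-\lambda^j\xi|>b$. Since $|\widehat\mu(\xi)|>\lambda^{\sigma m}$, at most $\gamma m$ indices are far, where $\gamma=\sigma\log\lambda/\log\theta$.

There is a constant $C_0$ which bounds the number of possibilities for $k_m$, and for $k_j$ given $k_{j+1}$. If neither $j$ nor $j+1$ is far, then $|k_j-\lambda^{-1}k_{j+1}|\leq b(1+\lambda^{-1})$, so $k_{j+1}$ determines $k_j$. The number of possibilities for $k_0$ is thus at most
\[
\sum_{i\leq\gamma m}\binom{m+1}{i}C_0^{2i+1},
\]
which is $\lesssim\lambda^{-\tau m}\lesssim T^\tau$ when $\sigma$ is small. As $|\xi-k_0|\lesssim1$, the lemma follows.
\end{proof}

Put $\sigma_0=\sigma(1/2)$. By \eqref{eF1}, a spanning measure satisfies
\begin{equation}\label{eslab}
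(\pi_u)_*\mu^{(n)}(B(t,r))\lesssim r\,(r^{-1/2}+r^{\sigma_0-1})\lesssim r^{\sigma_0},
\end{equation}
uniformly over $n$, $t$, $r\leq1$ and unit vectors $u$.

We now describe the exceptional sets. A probability measure $\nu$ on $\R^m$ is \emph{decaying} if there are $C,\kappa>0$ with $\nu\{v:|\ip vu|\leq\rho\}\leq C\rho^\kappa$ for all unit vectors $u$ and all $\rho>0$. A Borel set $E\subset\R^d$ is \emph{thin} if it is invariant under multiplication by non-zero scalars and is null for every decaying measure. Countable unions of thin sets are thin. A Frostman measure on $S^{d-1}$ with exponent greater than $d-2$ is decaying, so
\begin{equation}\label{ethin}
\dim_H(E\cap S^{d-1})\leq d-2\qquad\text{for every thin set }E.
\end{equation}

Given finite sets $Y_n\subset\R^d$, call $v$ \emph{separating} for $(Y_n)$ if there is $N$ such that, for infinitely many $n$, we have $|\ip v{y-y'}|>e^{-Nn}$ for all distinct $y,y'\in Y_n$.

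\begin{lemma}\label{lthin}
Suppose that, for some $A>1$, each $Y_n$ has at most $A^n$ points, at mutual distances at least $A^{-n}$. Then the vectors which are not separating for $(Y_n)$ form a thin set.
\end{lemma}

\begin{proof}
The set is Borel and invariant under non-zero scalars. If $\nu$ is decaying, then the vectors which violate the condition at level $n$ have $\nu$-measure at most $CA^{2n}(A^ne^{-Nn})^\kappa$. For large $N$ this tends to $0$. A vector which is not separating violates the condition at all large levels.
\end{proof}

Analytic maps provide decaying measures. Results of this type are due to Kleinbock, Lindenstrauss and Weiss \cite{KLW}; we include a proof of the case that we need.

\begin{lemma}\label{lanalytic}
Let $\mu$ be a spanning digit measure, or a self-similar measure $\mu=\sum_ip_i(f_i)_*\mu$, $p_i>0$, whose support lies in no hyperplane. Let $F:V\to\R^m$ be analytic on a connected open set $V\supset\spt\mu$, with linearly independent coordinates. Then $F_*\mu$ is decaying. In particular, a non-zero analytic function on $V$ is non-zero $\mu$-almost everywhere.
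\end{lemma}

\begin{proof}
First, the $\rho$-neighbourhood of any affine hyperplane has mass $\lesssim\rho^\kappa$, for some $\kappa>0$. For a digit measure and its tails this is \eqref{eslab}. For a self-similar measure, let $M(\rho)$ be the supremum of these masses. The support has positive width, so there is $\ell$ such that, for small $\rho$, every such neighbourhood misses some cylinder of level $\ell$. Hence $M(\rho)\leq(1-p_{\min}^\ell)M(\rho\lambda_{\min}^{-\ell})$, which gives the claim.

For a unit vector $u$, the function $F_u=\ip Fu$ vanishes to finite order at every point. By compactness there are $\ell$ and $c>0$ such that $\max_{|\gamma|\leq\ell}|\partial^\gamma F_u(x)|\geq c$ for all $u$ and all $x\in\spt\mu$. Let $\rho_j=\rho^{4^{-j}}$, with $\rho$ so small that $\rho_\ell<c$. Suppose that $x\in\spt\mu$ and $|F_u(x)|\leq\rho$. Let $j+1$ be the least order at which some derivative of $F_u$ at $x$ exceeds $\rho_{j+1}$ in modulus. Then $0\leq j<\ell$, and for some $\gamma$ with $|\gamma|=j$ the point $x$ lies in
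\[
S_\gamma=\{x\in\spt\mu:|\partial^\gamma F_u(x)|\leq\rho_j,\ |\nabla\partial^\gamma F_u(x)|>\rho_j^{1/4}\}.
\]
Write $\mu$ as an average of similar copies of itself, or of a tail, with ratios comparable to $\rho_j^{1/2}$. If $x,x'\in S_\gamma$ lie in the support of one copy, then $|\ip{\nabla\partial^\gamma F_u(x)}{x'-x}|\lesssim\rho_j$ by Taylor's formula. So within each copy $S_\gamma$ lies at distance $O(\rho_j^{3/4})$ from a hyperplane. It follows that $\mu(S_\gamma)\lesssim\rho_j^{\kappa/4}\leq\rho^{\kappa4^{-\ell}}$, and we sum over $\gamma$.
\end{proof}

We turn to subsystems, following Peres and Shmerkin \cite[Proposition~6]{PS}. For $t>0$, a finite set $W$ of non-empty words is \emph{$t$-large} if $\sum_{w\in W}\lambda_w^t>1$. It is \emph{separated} if the sets $f_w(\Lambda)$, $w\in W$, are disjoint. If $W$ has both properties, then $\{f_w\}_{w\in W}$ satisfies the SSC and its attractor is a subset of $\Lambda$ of dimension greater than $t$. Let $B$ be a ball with $f_i(B)\subset B$ for all $i$. We record two facts.
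\begin{enumerate}
\item[(a)] Let $L$ be the identity or a map $\pi_u$, and let $0<t<\dim_HL(\Lambda)$. Then there is a $t$-large $W$ for which the sets $Lf_w(B)$, $w\in W$, are disjoint.
\item[(b)] If $W$ is separated and $t$-large, then so is the set $W^n$ of $n$-fold concatenations. If $W^n$ is partitioned into $e^{o(n)}$ classes, then for large $n$ one of the classes is $t$-large.
\end{enumerate}
For (a), consider the words whose ratio first drops below $r$, and select a maximal disjoint family among the balls $Lf_w(B)$. Bounded dilates of the selected balls cover $L(\Lambda)$, so for small $r$ there are more than $(\lambda_{\min}r)^{-t}$ of them. For (b), note that $\sum_{w\in W^n}\lambda_w^t$ grows exponentially.

\begin{prop}\label{psub}
Let $\Lambda\subset\R^d$, $d\geq1$, be a virtually abelian self-similar set lying in no hyperplane. Let $k\in\{1,2\}$ and $0<s<\dim_H\Lambda/k$. There are a contracting linear similarity $M$ and finite sets $D_0,\dots,D_k$, none contained in a hyperplane, such that each IFS $\{Mx+a\}_{a\in D_i}$ satisfies the SSC, and their attractors $K_i$ satisfy
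\[
K_0+\dots+K_k\subset\Lambda,\qquad\dim_HK_i>s\quad(1\leq i\leq k).
\]
\end{prop}

\begin{proof}
The linear parts of the maps $f_w$ lie in a finitely generated virtually abelian group, which has polynomial growth. By (a) and (b), there is a separated $ks$-large family $W$ whose members have the same linear part.

Choose words $u_0,\dots,u_d$ such that any $d+1$ points, one from each $f_{u_j}(\Lambda)$, are affinely independent. After replacing these words by powers, we may assume that their linear parts commute. The cyclic products $c_j=u_j\cdots u_du_0\cdots u_{j-1}$ then have equal linear parts. For large $n$, the family $\{c_jw:0\leq j\leq d,\ w\in W^n\}$ is separated and $ks$-large. It defines an IFS $\{M_0x+a\}_{a\in D}$, with $D$ in no hyperplane, whose attractor $K\subset\Lambda$ has dimension greater than $ks$.

For an integer $p\geq1$, put
\[
M=M_0^{kp+1},\qquad D_0=D,\qquad D_i=\sum_{j=(i-1)p+1}^{ip}M_0^jD\quad(1\leq i\leq k).
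\]
Then $K_0+\dots+K_k=K$. Up to conjugation by a translation, each new system is a subsystem of an iterate of $\{M_0x+a\}_{a\in D}$, so it satisfies the SSC. For $i\geq1$ we have $\dim_HK_i=\frac p{kp+1}\dim_HK$, which exceeds $s$ when $p$ is large.
\end{proof}

The deep input for parts (2) and (3) is the following case of \cite[Theorem~1.11]{S2}.

\begin{theorem}[Shmerkin]\label{tSh}
Let $S$ be a minimal translation of a compact metrizable abelian group $\Omega$, with Haar measure $\PP$, and let $\lambda\in(0,1)$. Let $\Delta(\omega)$, $\omega\in\Omega$, be probability measures supported on a bounded number of points of a fixed compact interval. Assume that the number, positions and masses of the atoms are continuous at $\PP$-almost every $\omega$. Let $\nu_\omega$ be the law of $\sum_{j\geq0}\lambda^jZ_j$, where the $Z_j\sim\Delta(S^j\omega)$ are independent, and assume that no $\nu_\omega$ has atoms.

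Suppose that for almost every $\omega$ there is $N$ such that, for infinitely many $n$, the sums $\sum_{j<n}\lambda^jz_j$ given by different choices of $z_j\in\spt\Delta(S^j\omega)$ are $\lambda^{Nn}$-separated. Then for every $q>1$, uniformly in $\omega\in\Omega$,
\[
\lim_{m\to\infty}\frac{-\log\sum_I\nu_\omega(I)^q}{(q-1)m\log2}
=\min\left\{1,\frac{\int\log\sum_z\Delta(\omega')(\{z\})^q\,d\PP(\omega')}{(q-1)\log\lambda}\right\},
\]
where $I$ runs over the dyadic intervals of length $2^{-m}$.
\end{theorem}

In \cite{S2} the map $\omega\mapsto\nu_\omega$ is also required to be continuous almost everywhere. This follows from the assumptions above, since almost every orbit consists of continuity points of $\Delta$.

\begin{prop}\label{pfactors}
Let $\Lambda\subset\R^d$ be a virtually abelian self-similar set or a product set, lying in no hyperplane. Let $k\in\{1,2\}$, and let $0<s\leq1$ satisfy $ks<\dim_H\Lambda$. There are spanning digit measures $\alpha_0,\dots,\alpha_k$ with a common ratio, and a thin set $E\ni0$, such that $\spt(\alpha_0*\dots*\alpha_k)\subset\Lambda$ and, for every $v\notin E$, each of $\alpha_1,\dots,\alpha_k$ has every exponent $a\in(0,s)$ along $\pi_v$.
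\end{prop}

\begin{proof}
We construct $\Omega,S,\lambda$ as in Theorem~\ref{tSh}, together with finite sets $D_i(\omega)\subset\R^d$. Let $\alpha_{i,\omega}$ be the digit measure whose $n$th digit is uniform on $D_i(S^n\omega)$. We will take $\alpha_i=\alpha_{i,\omega}$ with $\omega$ the identity element. Every tail of $\alpha_i$ is then one of the $\alpha_{i,\omega}$.

In the self-similar case, apply Proposition~\ref{psub} and write $M=\lambda O$. Let $\Omega$ be the closure of $\{O^n\}$, and put $S\omega=\omega O$ and $D_i(\omega)=\omega D_i$. Then $\spt\alpha_i=K_i$.

In the product case $\dim_H\Lambda=\sum_j\dim_H\Lambda_j$, because self-similar sets have equal Hausdorff and box dimensions \cite{F}. Write $s=\sum_js_j$ with $0<s_j<\dim_H\Lambda_j/k$. Proposition~\ref{psub}, applied to $\Lambda_j$ and $s_j$, gives sets $D_{i,j}$, attractors $K_{i,j}$ and a multiplier $M_j$. Passing to second iterates, we may write $M_j=e^{-\ell_j}$. Put $\ell=\max_j\ell_j$ and $\lambda=e^{-\ell}$. Let $S$ be the translation of $\prod_j\R/\ell_j\Z$ by $(-\ell,\dots,-\ell)$, let $\Omega$ be the orbit closure of $0$, and put
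\[
D_i(\omega)=\prod_{j=1}^d\Big(\sum_{p\in(\omega_j+\ell_j\Z)\cap[0,\ell)}e^{-p}D_{i,j}\Big),
\]
a Cartesian product of sumsets. This regroups the powers of each $M_j$ by size, and so $\spt\alpha_i=\prod_jK_{i,j}$.

In both cases $\spt(\alpha_0*\dots*\alpha_k)\subset\Lambda$, and the following hold.
\begin{enumerate}
\item[(i)] The sets $D_i(\omega)$ are uniformly bounded in norm and cardinality, and every $\alpha_{i,\omega}$ is spanning.
\item[(ii)] The map $D_i$ is Borel and continuous almost everywhere. Indeed, in the product case the $j$th factor can jump only where $\omega_j\equiv0$ or $\omega_j\equiv\ell$, and the coordinate $\omega_j$ is either locally constant on $\Omega$ or uniformly distributed on the circle.
\item[(iii)] The sums $\sum_{m<n}\lambda^ma_m$ given by different choices of $a_m\in D_i(S^m\omega)$ are at distance $\gtrsim\lambda^n$ from each other, by the SSC. Denote the set of these sums by $Y_{i,n}(\omega)$.
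\item[(iv)] For $i\geq1$, $\int\log\#D_i(\omega)\,d\PP>s\log(1/\lambda)$. Indeed, in the product case the number of $p$ in the $j$th sum has average $\ell/\ell_j$ along every orbit, so the integral equals $\ell\sum_j\dim_HK_{i,j}$.
\end{enumerate}

Let $E$ consist of $0$ and of all $v$ which, for some $i\geq1$ and a set of $\omega$ of positive measure, are not separating for $(Y_{i,n}(\omega))_n$. By Lemma~\ref{lthin} and Fubini's theorem, $E$ is thin.

Fix $v\notin E$ and $i\geq1$, and let $\Delta(\omega)$ be the image under $\pi_v$ of the uniform measure on $D_i(\omega)$. For almost every $\omega$ the separation hypothesis of Theorem~\ref{tSh} holds, and $\pi_v$ is injective on $D_i(\omega)$. With (ii), this gives the continuity hypothesis. The measures $\nu_\omega=(\pi_v)_*\alpha_{i,\omega}$ have no atoms by \eqref{eslab}. By (iv), the limit in Theorem~\ref{tSh} is at least $s$. Given $a<s$, choose $q$ with $a<s(1-1/q)$. Then $\nu_\omega(I)\lesssim|I|^a$ for all dyadic intervals $I$, uniformly in $\omega$.
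\end{proof}

\section{Densities of non-linear projections}

The next proposition is the heart of the paper. The scalar $b$ in it is arbitrary, so the non-linearity of $h$ may be as weak as we like. This is what allows us to pass to small cylinders.

\begin{prop}\label{pdensity}
Let $k\in\{1,2\}$ and $\mu=\alpha_0*\dots*\alpha_k$, where the $\alpha_i$ are digit measures with ratio $\lambda$ and $\alpha_0$ is spanning. Let $B=B(0,R)$ be large for all these measures. Let $v$ be a unit vector such that $\alpha_1,\dots,\alpha_k$ have every exponent $a\in(0,1)$ along $\pi_v$. Let $H$ be a symmetric matrix and $e\perp v$ a unit vector such that $He\neq0$ if $k=1$, and $He\notin\R v$ if $k=2$.

Then there is $\eta>0$ with the following property. If $h$ is $C^2$ on $B$ and, for some $b>0$,
\begin{equation}\label{eclose}
|\nabla h-v|\leq\eta\quad\text{and}\quad\|b\Hess h-H\|\leq\eta\qquad\text{on }B,
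\end{equation}
then every measure $h_*\mu^{(n)}$ is absolutely continuous. If $k=2$, its density is continuous.
\end{prop}

\begin{proof}
Let $\sigma(\cdot)$ be given by Lemma~\ref{lEK} for $\alpha_0$. Fix, in this order,
\[
\sigma_0=\sigma(1/2),\qquad\kappa=\sigma_0/2,\qquad\sigma=\sigma(\kappa/2)\leq\kappa/2,\qquad\varepsilon=\sigma/6.
\]
These numbers depend only on $\alpha_0$.

\smallskip\noindent\emph{Step 1: the choice of $\eta$.}
For $\eta\leq1/2$ and $h$ satisfying \eqref{eclose}, we measure the direction of $\nabla h$ by
\[
\varphi=\frac{\ip{\nabla h}e}{\ip{\nabla h}v},\qquad\text{so that}\qquad
\nabla\varphi=\frac{(\Hess h)e-\varphi\,(\Hess h)v}{\ip{\nabla h}v}.
\]
Then $|\varphi|\leq2\eta\leq1$ and $|\nabla(b\varphi)-He|\lesssim\eta$ on $B$, with a constant depending only on $H$.

By \eqref{eslab}, $\mu$ has exponent $\sigma_0>\kappa$ along $\pi_{He}$. If $k=2$, we claim that $\mu$ has exponent $1+\sigma_0-\varepsilon>1+\kappa$ along $L=(\pi_v,\pi_{He})$. For $\zeta\in\R^d$ and $i=1,2$, the function $\xi_1\mapsto\widehat{\alpha_i^{(n)}}(\xi_1v+\zeta)$ is the Fourier transform of a complex measure whose total variation is dominated by $(\pi_v)_*\alpha_i^{(n)}$. By \eqref{eF2} and the Cauchy--Schwarz inequality, for $r\leq1$,
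\[
\int_{|\xi_1|\leq1/r}\big|\widehat{\alpha_1^{(n)}}\,\widehat{\alpha_2^{(n)}}\big|(\xi_1v+\zeta)\,d\xi_1\lesssim r^{-\varepsilon},
\]
uniformly in $\zeta$ and $n$. Since $v$ and $He$ are independent, Lemma~\ref{lEK} shows that the points $(\xi_1,\xi_2)\in B(0,1/r)$ with $|\widehat{\alpha_0^{(n)}}(\xi_1v+\xi_2He)|>r^{\sigma_0}$ form a set of area $\lesssim r^{-1/2}$. Now \eqref{eF1} gives
\[
L_*\mu^{(n)}(B(t,r))\lesssim r^2\big(r^{-1/2}+r^{\sigma_0}r^{-1}r^{-\varepsilon}\big)\lesssim r^{1+\sigma_0-\varepsilon},
\]
as claimed.

By Lemma~\ref{lstable}, if $\eta$ is small enough then, for all $n\geq0$, $t\in\R$ and $r>0$,
\begin{align}
(\pi_u)_*\alpha_i^{(n)}(B(t,r))&\lesssim r^{1-\varepsilon}&&\text{if }|u-v|\leq\eta,\ 1\leq i\leq k,\label{elin}\\
\tilde h_*\mu^{(n)}(B(t,r))&\lesssim r^{1-\varepsilon}&&\text{if }|\nabla\tilde h-v|\leq\eta\text{ on }B,\label{enonlin}
\end{align}
with constants independent of $u$ and of the $C^1$ function $\tilde h$. We make $\eta$ so small that the same lemma also applies to $b\varphi$ if $k=1$, and to $(h,b\varphi)$ if $k=2$. This gives, for all $p\in\R$,
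\begin{align}
\mu^{(n)}\{|\varphi-p|\leq r\}&\lesssim r^\kappa&&\text{if }k=1,\label{edir1}\\
\mu^{(n)}\{|\varphi-p|\leq r,\ |h-t|\leq r\}&\lesssim r^{1+\kappa}&&\text{if }k=2.\label{edir2}
\end{align}
Here the constants depend on $b$, but the exponents do not. From now on $h$ and $b$ are fixed, and constants may depend on them. Since the estimates above hold for all tails, it suffices to treat $h_*\mu$.

For $k=2$ we need a two-scale form of \eqref{edir2}:
\begin{equation}\label{etwoscale}
\mu\{|\varphi-p|\leq\rho,\ |h-t|\leq r\}\lesssim\rho^{1+\kappa}(r/\rho)^{1-\varepsilon}\leq\rho^\kappa r^{1-\varepsilon}\qquad(0<r\leq\rho\leq1).
\end{equation}
To prove it, take $m$ with $\lambda^m$ comparable to $\rho$, and write $x=y+\lambda^mz$ with $y\sim\mu_m$. If the event is possible for a given $y$, then $|\varphi-p|\lesssim\rho$ and $|h-t|\lesssim\rho$ on all of $y+\lambda^mB$. By \eqref{edir2}, such $y$ have total mass $\lesssim\rho^{1+\kappa}$. For each of them the conditional probability of the event is $\lesssim(r/\rho)^{1-\varepsilon}$, by \eqref{enonlin} for $\tilde h(z)=\lambda^{-m}h(y+\lambda^mz)$.

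\smallskip\noindent\emph{Step 2: linearisation.}
Take a Schwartz function $\psi$ on $\R$ such that $\widehat\psi$ is supported in $\{1/2\leq|\xi|\leq2\}$ and $\sum_{j\in\Z}\widehat\psi(2^{-j}\xi)=1$ for $\xi\neq0$. Put
\[
\psi_\delta(t)=\delta^{-1}\psi(t/\delta),\qquad\Psi_\delta(t)=\delta^{-1}(1+|t|/\delta)^{-2}.
\]
Summing over intervals of length $\delta$, we see that every finite measure $\nu$ on $\R$ satisfies
\begin{equation}\label{eweight}
\|\Psi_\delta*\nu\|_\infty\lesssim\delta^{-1}\sup_t\nu(B(t,\delta)).
\end{equation}
As a distribution, $h_*\mu$ is the sum of a smooth integrable function and $\sum_{j\geq0}\psi_{2^{-j}}*h_*\mu$. It is therefore enough to prove that, for small $\delta$,
\begin{equation}\label{egoal}
\|\psi_\delta*h_*\mu\|_1\lesssim\delta^{\sigma/6}\quad\text{if }k=1,\qquad
\|\psi_\delta*h_*\mu\|_\infty\lesssim\delta^{\sigma/6}\quad\text{if }k=2.
\end{equation}

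Choose $n$ with $\lambda^n\leq\delta^{2/3}<\lambda^{n-1}$, and put $r=\lambda^n$ and $\rho=\delta/r$. Then $\rho$ is comparable to $\delta^{1/3}$, and we have $r\leq\rho\leq1$ and $r^2\leq\rho\delta$. For $y\in\spt\mu_n$, $z\in B$ and $x=y+rz$,
\[
h(x)=h(y)+r\ip{\nabla h(y)}z+O(\rho\delta).
\]
By the mean value theorem, dropping the error term changes $\psi_\delta(t-h(x))$ by $O(\rho\Psi_\delta(t-h(x)))$. Hence
\begin{equation}\label{edecomp}
\psi_\delta*h_*\mu(t)=\int\frac1rF_y\Big(\frac{t-h(y)}r\Big)\,d\mu_n(y)+O\big(\rho\,\Psi_\delta*h_*\mu(t)\big),
\end{equation}
where $F_y=\psi_\rho*(\pi_{\nabla h(y)})_*\mu^{(n)}$. The projected measure is supported in $[-3R/2,3R/2]$, so
\begin{equation}\label{etail}
|F_y(t)|\lesssim\rho\,t^{-2}\qquad\text{for }|t|\geq3R.
\end{equation}

\smallskip\noindent\emph{Step 3: good and bad cylinders.}
Call $y\in\spt\mu_n$ \emph{good} if
\[
|\widehat{\alpha_0^{(n)}}(\xi\nabla h(y))|\leq\rho^\sigma\qquad\text{whenever }1/(2\rho)\leq|\xi|\leq2/\rho,
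\]
and \emph{bad} otherwise. To each bad $y$ attach a vector $\zeta=\xi\nabla h(y)$ at which the inequality fails. By Lemma~\ref{lEK} with $T=3/\rho$, these vectors lie in $O(\rho^{-\kappa/2})$ unit balls. If the vectors $\zeta,\zeta'$ attached to $y,y'$ lie in the same ball, then
\[
|\varphi(y)-\varphi(y')|=\frac{|\ip{\zeta-\zeta'}e-\varphi(y')\ip{\zeta-\zeta'}v|}{|\ip\zeta v|}\leq16\rho.
\]
Moreover, $\varphi$ is Lipschitz and $r\leq\rho$. So there is a finite set $\mathcal P\subset\R$ such that
\begin{equation}\label{ebad}
\#\mathcal P\lesssim\rho^{-\kappa/2},\qquad\dist(\varphi(y+rz),\mathcal P)\leq\rho\quad\text{for all bad $y$ and all }z\in B.
\end{equation}

On the other hand, $\widehat{F_y}(\xi)=\widehat\psi(\rho\xi)\prod_{i=0}^k\widehat{\alpha_i^{(n)}}(\xi\nabla h(y))$. By \eqref{eF2} and \eqref{elin}, each factor with $i\geq1$ has $L^2$ norm $\lesssim\rho^{-\varepsilon/2}$ on $\{|\xi|\leq2/\rho\}$. Thus for good $y$,
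\begin{equation}\label{egood}
\|F_y\|_2\lesssim\rho^{\sigma-\varepsilon}\quad\text{if }k=1,\qquad
\|F_y\|_\infty\leq\|\widehat{F_y}\|_1\lesssim\rho^{\sigma-\varepsilon}\quad\text{if }k=2.
\end{equation}

\smallskip\noindent\emph{Step 4: the case $k=1$.}
For good $y$, \eqref{egood} and \eqref{etail} give $\|F_y\|_1\lesssim\rho^{\sigma-\varepsilon}$. For every $y$ we have $\|F_y\|_1\leq\|\psi\|_1$. By \eqref{ebad} and \eqref{edir1}, the bad $y$ have $\mu_n$-measure $\lesssim\rho^{\kappa/2}$. Integrating \eqref{edecomp} in $t$, we obtain
\[
\|\psi_\delta*h_*\mu\|_1\lesssim\rho^{\sigma-\varepsilon}+\rho^{\kappa/2}+\rho\lesssim\delta^{\sigma/6}.
\]

\smallskip\noindent\emph{Step 5: the case $k=2$.}
For good $y$, \eqref{egood} and \eqref{etail} give $|F_y|\lesssim\rho^{\sigma-\varepsilon}\Psi_1$. For every $y$, \eqref{enonlin}, \eqref{eweight} and \eqref{etail} give $|F_y|\lesssim\rho^{-\varepsilon}\Psi_1$. Also, $\Psi_r(t-h(y))$ is comparable to $\Psi_r(t-h(y+rz))$ for all $z\in B$. By \eqref{ebad}, the integral in \eqref{edecomp} is therefore bounded by a constant times
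\[
\rho^{\sigma-\varepsilon}\int\Psi_r(t-h(x))\,d\mu(x)+\rho^{-\varepsilon}\sum_{p\in\mathcal P}\int_{\{|\varphi-p|\leq\rho\}}\Psi_r(t-h(x))\,d\mu(x).
\]
We estimate each integral by \eqref{eweight}. The first is $\lesssim r^{-\varepsilon}$ by \eqref{enonlin}, and each of the others is $\lesssim\rho^\kappa r^{-\varepsilon}$ by \eqref{etwoscale}. Likewise, the error term in \eqref{edecomp} is $\lesssim\rho\delta^{-\varepsilon}$. Since $r\rho=\delta$,
\[
\|\psi_\delta*h_*\mu\|_\infty\lesssim(\rho^\sigma+\rho^{\kappa/2}+\rho)\,\delta^{-\varepsilon}\lesssim\delta^{\sigma/3-\varepsilon}=\delta^{\sigma/6}.
\]
This proves \eqref{egoal}.
\end{proof}

\section{Dimension under arbitrary rotations}

For a general rotation group we have no convolution structure, and we rely on two other results. As usual, $\dim_H\nu=\inf\{\dim_HA:\nu(A)>0\}$.

\begin{theorem}[Hochman]\label{tH}
Let $\nu$ be a self-similar measure on $\R^m$, with weights $p_i>0$ and ratios $\lambda_i$, and let $a\in\spt\nu$. Suppose that there is $N$ such that, for infinitely many $n$, $|f_w(a)-f_{w'}(a)|\geq e^{-Nn}$ for all distinct words $w,w'$ of length $n$. Then
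\[
\dim_H\nu\geq\min\Big\{1,\frac{\sum_ip_i\log p_i}{\sum_ip_i\log\lambda_i}\Big\}.
\]
\end{theorem}

This is a consequence of \cite[Theorem~1.5]{H} and the comment after it, applied in the affine hull of $\spt\nu$. Under exponential separation, that theorem leaves two possibilities. Either $\nu$ has the expected dimension, or its conditional measures on the translates of some non-zero subspace have full dimension, and then $\dim_H\nu\geq1$.

\begin{theorem}[Algom and Shmerkin]\label{tAS}
Let $\nu$ be a self-similar measure on $\R^m$, $m\geq2$, let $G$ be the closed group generated by the orthogonal parts of its IFS, and let $u\neq0$. Suppose that the orbit $Gu$ contains a smooth curve $\gamma$ along which $\gamma,\gamma',\dots,\gamma^{(m-1)}$ are linearly independent. Then $\dim_H(\pi_u)_*\nu=\min\{1,\dim_H\nu\}$.
\end{theorem}

This is the case of lines in \cite[Theorem~1.2]{AS}; the adapted curve required there is a primitive of $\gamma$.

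\begin{prop}\label{pdim}
Let $\Lambda$ be self-similar, let $0<t<\min\{1,\dim_H\Lambda\}$, and let $B$ be a ball with $f_i(B)\subset B$ for all $i$. There is a thin set $E_t$ with the following property. For each $v\notin E_t$ there is $\eta>0$ such that $\dim_Hh(\Lambda)\geq t$ for every $C^1$ function $h$ with $|\nabla h-v|\leq\eta$ on $B$.
\end{prop}

\begin{proof}
Among the separated $t$-large families $W$, choose one for which the closed group $G$ generated by $\{O_w\}_{w\in W}$ has the least dimension and, subject to that, the fewest components. Then $G$ is connected. Indeed, (b) gives a separated $t$-large family whose orthogonal parts lie in a single coset of the identity component $G^\circ$. A power of that family has all its orthogonal parts in $G^\circ$, and by minimality of the dimension its group equals $G^\circ$.

Replacing $\Phi$ by $\{f_w\}_{w\in W}$, we may thus assume that the SSC holds and that $G$ is connected. Let $\mu$ be the self-similar measure with weights $\lambda_i^{\dim_H\Lambda}$, and fix $a\in\Lambda$. Let $E_t$ be the set of vectors which are not separating for $Y_n=\{f_w(a):|w|=n\}$. It contains $0$, and it is thin by Lemma~\ref{lthin}.

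Fix $v\notin E_t$. We claim that
\begin{equation}\label{eorbit}
\dim_H\pi_u(\Lambda)>t\qquad\text{for every }u\in Gv.
\end{equation}
Let $U$ be the span of $Gv$, let $m=\dim U$, and let $P$ be the orthogonal projection onto $U$. Since $P$ commutes with $G$, the measure $P_*\mu$ is self-similar on $U$, with the same weights and ratios as $\mu$ and with group $G|_U$. As $|\ip vy|\leq|v||Py|$, Theorem~\ref{tH} gives $\dim_HP_*\mu>t$. For $u\in U$ we have $\pi_u=\pi_u\circ P$, so \eqref{eorbit} follows if $m=1$.

Suppose that $m\geq2$. As $G$ is compact and connected, there are $A_1,\dots,A_m$ in its Lie algebra such that the vectors $\exp(A_j)v$ form a basis of $U$. Take polynomials $P_j$ with $P_j(i)=\delta_{ij}$ for $1\leq i,j\leq m$. The analytic curve $\gamma(\theta)=\exp(\sum_jP_j(\theta)A_j)v$ lies in $Gv$ and spans $U$. Its Wronskian is therefore non-zero on some interval, and Theorem~\ref{tAS} gives \eqref{eorbit}.

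We finish with a tree construction, as in \cite{PS}. By \eqref{eorbit} and (a), each $u\in Gv$ has a $t$-large family for which the intervals $\pi_uf_w(B)$ are disjoint. A function whose gradient is within $\eta$ of $u$ on $B$ differs there from $\pi_u$ by a constant plus $O(\eta)$. By compactness of $Gv$, there are $\eta,c>0$ and finitely many $t$-large families with the following property. If $|\nabla\phi-u|\leq\eta$ on $B$ for some $u\in Gv$, then one of these families, $W(\phi)$, has its intervals $\phi(f_w(B))$ at mutual distances at least $c$.

Let $|\nabla h-v|\leq\eta$ on $B$. For every word $w$, the gradient of $h_w=\lambda_w^{-1}h\circ f_w$ is within $\eta$ of $O_w^{-1}v\in Gv$. Starting from the empty word, give each word $w$ the children $ww'$, $w'\in W(h_w)$. Divide the mass of $w$ among them in proportion to $\lambda_{w'}^t$. Then $w$ has mass at most $\lambda_w^t$, and the intervals $h(f_{ww'}(B))$ of its children lie in $h(f_w(B))$ and are $c\lambda_w$-separated. We obtain a non-atomic probability measure $\nu$ on a Cantor set $C\subset h(\Lambda)$.

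If an interval $I$ contains two points of $C$, let $w$ be the last vertex with $I\cap C\subset h(f_w(B))$. Then $I$ meets the intervals of two children of $w$, so $\nu(I)\leq\lambda_w^t\leq(|I|/c)^t$. Hence $\dim_Hh(\Lambda)\geq t$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{tpoint}]
Let $E$ be the union of the thin sets given by Propositions~\ref{pfactors} and~\ref{pdim}, whenever they apply to $\Lambda$, over all admissible $k$ and rational $s$ and $t$. Then $E$ is thin, and \eqref{ethin} gives the dimension bound. Let $x\in\Lambda$ and $v=\nabla g(x)\notin E$. Multiplying $g$ by a constant, we may assume that $|v|=1$.

There are affine maps $A_j(z)=r_jL_jz+x_j$ such that
\[
A_j(\Lambda)\subset\Lambda,\qquad0<r_j\to0,\qquad L_j\to I,\qquad x_j\to x.
\]
In the self-similar case, take a word $w$ of length $j$ with $x\in f_w(\Lambda)$. Let $A_j=f_w^m$, where $m\geq1$ is chosen so that $\|O_w^m-I\|<1/j$. In the product case, take such a word $w_i$ in each coordinate. By Dirichlet's theorem there are positive even integers $m_i$ for which the numbers $m_i\log\lambda_{w_i}$ differ from each other by less than $1/j$. Let $A_j$ be the product of the maps $f_{w_i}^{m_i}$.

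Put $h_j=r_j^{-1}g\circ A_j$. Then $r_jh_j(\Lambda)\subset g(\Lambda)$. On any fixed ball, $h_j$ is defined for large $j$ and $\nabla h_j\to v$ uniformly. If $g$ is $C^2$, then also $r_j^{-1}\Hess h_j\to H:=\Hess g(x)$ uniformly.

The upper bound in (1) holds because $g$ is locally Lipschitz. For a self-similar set, the lower bound follows by applying Proposition~\ref{pdim} to $h_j$ with $j$ large. For a product set, take $0<a<s<\min\{1,\dim_H\Lambda\}$ with $s$ rational, and apply Proposition~\ref{pfactors} with $k=1$. By Lemma~\ref{lstable}, for large $j$ the measure $(h_j)_*(\alpha_0*\alpha_1)$ gives mass $\lesssim r^a$ to every interval of length $r$. Hence $\dim_Hg(\Lambda)\geq a$, and (1) follows.

The derivative $Dn_g(x)$ is $H$ followed by the orthogonal projection onto $v^\perp$. As $H$ is symmetric, the hypothesis of (2) gives a unit vector $e\perp v$ with $He\neq0$. The hypothesis of (3) gives a unit vector $e\perp v$ with $\ip{He}e\neq0$, and then $He\notin\R v$. Apply Proposition~\ref{pfactors} with $s=1$, taking $k=1$ for (2) and $k=2$ for (3). For large $j$, the function $h_j$ satisfies \eqref{eclose} with $b=r_j^{-1}$. By Proposition~\ref{pdensity}, the compact set $h_j(\Lambda)$ supports an absolutely continuous probability measure, whose density is continuous if $k=2$. This proves (2) and (3).
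\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
Let $\mu$ be a self-similar measure with support $\Lambda$ or, for a product set, a spanning digit measure on $\Lambda$ given by Proposition~\ref{pfactors}. By Lemma~\ref{lanalytic}, $(\nabla g)_*\mu$ is decaying. The set $E$ constructed above is thin, so $\nabla g(x)\notin E$ for $\mu$-almost every $x$. This gives (1).

Put $Q=|\nabla g|^2I-\nabla g\,\nabla g^T$. At a point where $\nabla g\neq0$, the condition $Dn_g\neq0$ means that $Q\Hess g\neq0$, and $g$ is curved exactly when $Q(\Hess g)Q\neq0$. Both matrices have analytic entries. The first does not vanish identically. Otherwise $n_g$ would be constant on an open set, and some directional derivative of $g$ would vanish there, and hence on $V$. The second does not vanish identically under the hypothesis of (3). By Lemma~\ref{lanalytic}, the condition needed in Theorem~\ref{tpoint}(2), respectively (3), holds at $\mu$-almost every point.
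\end{proof}

\begin{proof}[Proof of Theorem~\ref{tdist}]
The IFS preserves the affine hull of $\Lambda$, and restricting to the hull preserves the property of being virtually abelian. If $a'$ is the orthogonal projection of $a$ to the hull, then $|x-a|^2=|x-a'|^2+|a-a'|^2$ on it. The theorem is immediate if the hull is a point or a line. So we may assume that $d\geq2$ and that $\Lambda$ lies in no hyperplane. The function $|x-a|^2$ has independent partial derivatives and is curved away from $a$. The assertions on $D_a(\Lambda)$ thus follow from Theorem~\ref{tmain} on taking square roots.

It remains to find an interval in $D(\Lambda)$ when $\Lambda$ is virtually abelian and $\dim_H\Lambda>1$. Take $\alpha_0,\alpha_1$ and $E$ from Proposition~\ref{pfactors} with $k=s=1$. Let $\alpha_2$ be the image of $\alpha_1$ under $x\mapsto-x$. It has the same exponents as $\alpha_1$ along every $\pi_v$. Put $\mu=\alpha_0*\alpha_1*\alpha_2$, fix $a\in\spt\alpha_0$, and let $g(x)=|x-a|^2$. Since $\spt\alpha_0+\spt\alpha_1\subset\Lambda$, we have $\spt\mu-a\subset\Lambda-\Lambda$. So it suffices to find an interval in $g(\spt\mu)$.

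By Lemma~\ref{lanalytic}, there is $x\in\spt\mu$ with $\nabla g(x)\notin E$. Let $y_n\in\spt\mu_n$ be the partial sums of a digit expansion of $x$, and put
\[
h_n(z)=\frac{g(y_n+\lambda^nz)}{\lambda^n|\nabla g(x)|}.
\]
Then $\nabla h_n\to n_g(x)$ uniformly on balls, and $\Hess h_n$ is a positive constant multiple of $I$. By Proposition~\ref{pdensity} with $k=2$ and $H=I$, the measure $(h_n)_*\mu^{(n)}$ has a continuous density for large $n$. As $y_n+\lambda^n\spt\mu^{(n)}\subset\spt\mu$, the set $g(\spt\mu)$ contains an interval.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tprod}]
The product set $\Lambda_1\times\dots\times\Lambda_d$ lies in no hyperplane and has dimension $\sum_j\dim_H\Lambda_j$. The partial derivatives of $g(x)=x_1\cdots x_d$ are distinct monomials. At the point $(1,\dots,1)$, the vector $e=(1,-1,0,\dots,0)$ is orthogonal to $\nabla g$ and $\ip{(\Hess g)e}e=-2$. So Theorem~\ref{tmain} applies with $V=\R^d$.
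\end{proof}

We conclude with two consequences in $\R^3$, the setting of \cite{B}.

\begin{cor}\label{cB}
Let $\Lambda\subset\R^3$ and $g$ satisfy the hypotheses of \cite[Theorem~1.1]{B}, recalled in the introduction. Then Theorem~\ref{tpoint}(1) applies to $g$. If $g$ is $C^2$, then $g(\Lambda)$ has positive Lebesgue measure.
\end{cor}

\begin{proof}
By \cite[Theorem~3.1]{B}, the radial projection of $\Lambda\setminus\{0\}$ has dimension greater than $1$. So does its bi-Lipschitz image $n_g(\Lambda\setminus\{0\})$. Hence $\nabla g(x)\notin E$ for some $x\in\Lambda\setminus\{0\}$.

Let $g$ be $C^2$, and suppose that $Dn_g(x)=0$. The bi-Lipschitz condition then gives $\dist(y,\R x)=o(|y-x|)$ as $y\to x$ in $\Lambda$. This is impossible, because the cylinders containing $x$ are similar copies of a set which lies in no plane. So Theorem~\ref{tpoint}(2) applies.
\end{proof}

The second consequence uses the following case of a theorem from the preprint of Jin and Sahlsten \cite[Theorem~1.2]{JS}; nothing else in this paper depends on it. Let $\mu$ be a self-similar measure on $\R^3$ whose orthogonal parts generate a dense subgroup of $SO(3)$, and suppose that $\mu$ has finite $t$-energy for some $t>1$. Then, for every unit vector $u$, the measure $(\pi_u)_*\mu$ has a density $p_u$, and there are $C,c>0$ such that
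\begin{equation}\label{eJS}
\sup_u\|p_u-p_u*N_{2^{-j}}\|_1\leq Ce^{-cj^{1/3}}\qquad(j\geq1),
\end{equation}
where $N_a$ is the centred Gaussian density of variance $a^2$.

\begin{cor}\label{cR3}
For $d=3$, Theorem~\ref{tmain}(2) holds without any assumption on the rotations.
\end{cor}

\begin{proof}
As in the proof of Proposition~\ref{pdim}, there is a separated $1$-large family $W$ with orthogonal parts in $SO(3)$. Choose words $u_0,\dots,u_3$ such that any four points, one from each $f_{u_j}(\Lambda)$, are affinely independent. For large $n$, the family $\{u_ju_jw:0\leq j\leq3,\ w\in W^n\}$ is separated and $1$-large, its orthogonal parts lie in $SO(3)$, and its attractor lies in no plane. We replace $\Phi$ by this subsystem. Proper closed subgroups of $SO(3)$ are virtually abelian, so by Theorem~\ref{tmain} we may assume that the rotations are dense. The measure $\mu$ with weights $\lambda_i^{\dim_H\Lambda}$ then satisfies \eqref{eJS}.

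Since $\int\psi=0$, we have $\|\psi_\rho*N_a\|_1\lesssim\rho/a$. Taking a dyadic $a$ comparable to $\rho^{1/2}$, we get $\|\psi_\rho*p_u\|_1\lesssim\exp(-c'|\log\rho|^{1/3})$, uniformly in $u$. Let $B$ be a ball with $f_i(B)\subset B$ for all $i$. By Lemma~\ref{lanalytic}, there is a word $w$ such that $h=g\circ f_w$ is defined and has non-vanishing gradient on $B$. Write $\mu$ as an average of similar copies of itself with ratios comparable to $\delta^{2/3}$, and linearise $h$ on each copy as in \eqref{edecomp}. Each linearised term has $L^1$ norm $\|\psi_\rho*p_u\|_1$, for some $u$ and some $\rho$ comparable to $\delta^{1/3}$. Hence
\[
\|\psi_\delta*h_*\mu\|_1\lesssim\exp(-c''|\log\delta|^{1/3})+\delta^{1/3}.
\]
This is summable over dyadic $\delta$, so $h_*\mu$ is absolutely continuous.
\end{proof}

\begin{remark}\label{rsharp}
Let $C_N$ be the attractor of $\{x/N,\,(x+N-1)/N\}$. The set $C_5\times C_5\times[0,1]$ is homothetic and has dimension greater than $1$, but its image under any smooth function of the first two coordinates has dimension less than $1$. So the independence of the partial derivatives cannot be omitted from Theorem~\ref{tmain}. The set $(1,1)+C_4\times C_4$ has dimension exactly $1$, and its image under $x_2/x_1$ is Lebesgue null by Simon and Solomyak \cite{SiS}. So the strict inequality in (2) is necessary.
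\end{remark}

\begin{remark}
We do not know whether the threshold $2$ in (3) can be lowered to $1$. It arises because the bound on $\|F_y\|_\infty$ in \eqref{egood} uses two factors with projections of full dimension. For general rotation groups we have not proved (3), nor (2) when $d\geq4$. What is missing there is a substitute for the sumset in Proposition~\ref{psub}.
\end{remark}

\end{document}
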